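\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\id}{\mathrm{id}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}

\title[A Liouville theorem on Teichm\"uller spaces]{A Liouville theorem for vector fields on the universal, BMO- and VMO-Teichm\"uller spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that a nonzero holomorphic vector field on the universal, the BMO- or the VMO-Teichm\"uller space must grow doubly exponentially in the Teichm\"uller distance, and that this scale is the correct one. We deduce that the BMO-Teichm\"uller space, unlike the VMO-Teichm\"uller space, has no holomorphic contraction. The same holds for the universal Teichm\"uller space and the space of chord-arc curves. Moreover, none of these four spaces is biholomorphic to a starlike domain in a complex Banach space, or even to a holomorphic retract of one.
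\end{abstract}

\section{Introduction}

\subsection{Background on the universal Teichm\"uller space}
Let $\D$ be the unit disk, $\mathbb S$ its boundary, $\D^*$ its exterior, and $M(\D)$ the open unit ball of $L^\infty(\D)$. For $\mu\in M(\D)$, let $f^\mu$ be the quasiconformal homeomorphism of $\C$ with complex dilatation $\mu$ on $\D$ that is conformal on $\D^*$, with $f^\mu(z)=z+O(1/z)$. The Schwarzian derivative $\Phi(\mu)$ of $f^\mu|_{\D^*}$ lies in the Banach space $B$ of holomorphic functions with finite norm
$$
\Vert\varphi\Vert=\sup_{z\in\D^*}(|z|^2-1)^2|\varphi(z)|.
$$
The bounded domain $T=\Phi(M(\D))$ is the {\it universal Teichm\"uller space} in its Bers embedding. We write $d$ for the Teichm\"uller distance and $|v|_x$ for the Teichm\"uller norm of a tangent vector $v\in B$ at $x\in T$. The number
$$
K(x)=e^{2d(0,x)}
$$
is the least maximal dilatation of a map $f^\mu$ with $\Phi(\mu)=x$.

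Two classical questions concern the shape of Teichm\"uller spaces; see \cite{Kr1} for their history and for partial results. The first, from 1974, asks whether the Bers embedding is starlike. Krushkal showed in 1989 that for $T$ it is not. The second asks whether some other holomorphic embedding has a bounded convex image. It was posed by Royden in finite dimensions and by Sullivan for $T$. For closed surfaces it was answered negatively by Markovic \cite{Ma}, and local obstructions were found in \cite{GS, LPW}.

Both questions lead to an intrinsic one. A complex Banach manifold $Z$ is {\it holomorphically contractible} if there is a continuous map $H:Z\times[0,1]\to Z$ such that every $H_t=H(\cdot,t)$ is holomorphic, $H_0$ is the identity and $H_1$ is constant. Starlike domains have this property, and so do their holomorphic retracts. Whether Teichm\"uller spaces have it is a problem that goes back to Gorin. An affirmative answer for punctured spheres is claimed in \cite{Kr2}; the present paper deals only with infinite-dimensional spaces. There, Earle \cite{Ea} constructed a holomorphic contraction of the subspace $T_0\subset T$ of asymptotically conformal classes.

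\subsection{Background on the BMO- and VMO-Teichm\"uller spaces}
Let $\mathcal L$ be the Banach space of $\mu\in L^\infty(\D)$ for which $|\mu|^2(1-|z|^2)^{-1}dxdy$ is a Carleson measure. Its norm is $\Vert\mu\Vert_\infty$ plus the square root of the Carleson norm. The vanishing Carleson condition defines a closed subspace $\mathcal L_0$. The {\it BMO-} and {\it VMO-Teichm\"uller spaces} are
$$
T_b=\Phi(M(\D)\cap\mathcal L),\qquad T_v=\Phi(M(\D)\cap\mathcal L_0).
$$
They are domains in the Banach spaces $\mathcal B$ and $\mathcal B_0$ of those $\varphi\in B$ for which $|\varphi|^2(|z|^2-1)^3dxdy$ satisfies the corresponding Carleson condition near $\mathbb S$. The map $\Phi$ is holomorphic for these norms as well \cite{AZ, SW}. The points for which $f^\mu(\mathbb S)$ is a chord-arc curve form an open subset $T_c$ of $T_b$ (see \cite{AZ, Mat}).

Using the heat kernel variant of the Beurling--Ahlfors extension, Wei and Matsuzaki \cite{WM} proved that $T_v$ is real-analytically equivalent to the real Banach space ${\rm VMO}_{\R}(\mathbb S)$. They also obtained a real-analytic section of the Teichm\"uller projection and a real-analytic contraction of $T_v$. Fan and Hu \cite{FH} had shown that $T_v$ and the Weil--Petersson Teichm\"uller space are holomorphically contractible. In all these positive results, the regular elements are dense in the space, which is not so for $T_b$ and $T$.

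This leaves two questions. Is there a holomorphic contraction of $T_b$ or of $T$? And can $T_v$ be straightened by a biholomorphic map, as it can by a real-analytic one? To our knowledge, neither has been answered in the literature.

\subsection{Main results and plan of the paper}
Our principal result is a Liouville theorem for the tangent bundle.

\begin{theorem}\label{main}
Let $Z$ be one of $T$, $T_b$ and $T_v$.
\begin{enumerate}
\item[(i)] Let $V$ be a holomorphic vector field on $Z$. If there is a constant $C$ such that
\begin{equation}\label{growth}
|V(x)|_x\le\exp\big(CK(x)^{1/7}\big)\qquad(x\in Z),
\end{equation}
then $V$ vanishes identically {\rm (Theorem \ref{liouville}).}
\item[(ii)] There are absolute constants $C$ and $\alpha$ such that every constant vector field $v$ of the Bers embedding satisfies $|v|_x\le\exp(CK(x)^\alpha)\Vert v\Vert$ {\rm (Proposition \ref{constant}).}
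\end{enumerate}
\end{theorem}

Thus nonzero holomorphic vector fields first appear at the growth $\exp(e^{cd(0,x)})$. We do not know the critical value of $c$. The theorem constrains every holomorphic coordinate system on these spaces.

\begin{corollary}\label{realization}
Let $Z$ be one of $T$, $T_b$ and $T_v$, and let $\psi$ be a biholomorphic map of $Z$ onto a domain $\Omega$ in a complex Banach space. Then, for every $C$,
$$
\inf_{x\in Z}\ \exp\big(CK(x)^{1/7}\big)\dist(\psi(x),\partial\Omega)=0.
$$
\end{corollary}

Theorem \ref{main} also yields a stable form of Cartan's uniqueness theorem for $T$ (Theorem \ref{cartan}). From it we obtain the answers to the two questions above.

\begin{theorem}\label{applications}
The following statements hold.
\begin{enumerate}
\item[(i)] The spaces $T_b$, $T_c$ and $T$ are not holomorphically contractible {\rm (Theorem \ref{nocontraction}).} Neither is the Teichm\"uller space of a hyperbolic Riemann surface with unbounded injectivity radius {\rm (Theorem \ref{surfaces}).}
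\item[(ii)] None of $T_v$, $T_b$, $T_c$, $T$, $T_0$ and the Weil--Petersson Teichm\"uller space is a holomorphic retract of a starlike domain in a complex Banach space {\rm (Theorem \ref{nostar}).}
\end{enumerate}
\end{theorem}

By (i), holomorphic contractibility separates VMO from BMO. Statement (ii) applies to all embeddings at once, bounded or not, so it contains Krushkal's theorem and a negative answer to Sullivan's question. Since $M(\D)\cap\mathcal L_0$ is convex, it also shows that the section of \cite{WM} cannot be replaced by a holomorphic one.

The proof of Theorem \ref{main} (i) rests on an imbalance. To pinch a neck of width $\ell$ in a quasidisk, a dilatation that is polynomial in $\log(1/\ell)$ suffices. A quadratic differential concentrated at the neck, however, has norm of order $\ell^2$. On a strip of width $\ell$, we split a fixed differential into about $1/\ell$ concentrated pieces. For each piece, we open up the strip everywhere except at that piece, by shifting a contour of integration. A multiscale average over real deformations allows all these shifts at a small cost.

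Several auxiliary ideas come from elsewhere. The Gaussian decomposition is that of Baouendi and Treves \cite{BT}, and the contour shift is modelled on boundary values of ultradistributions \cite{Ko}. The iteration arguments of Section 5 go back to H.~Cartan; see \cite{Vi} for Banach spaces. Our use of Phillips' lemma is analogous to Lotz's theorem \cite{Lo} on semigroups on $L^\infty$.

Section 2 collects facts on the Bers embedding. In Section 3, we estimate deformations of a strip with a narrow neck, and in Section 4, we prove Theorem \ref{main} and Corollary \ref{realization}. Section 5 treats holomorphic maps close to the identity. Theorem \ref{applications} is proved in Section 6.

\section{Preliminaries on the Bers embedding and dilations}

The letter $C$ stands for constants that may change from line to line. We put $D_R=\{x\in T\mid d(0,x)\le R\}$. The following facts can be found in \cite{Ga, Le, Na}; for (T2), see also \cite{EKK}.

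\begin{itemize}
\item[(T1)] The map $\Phi$ is a holomorphic split submersion, and $\Vert x\Vert<6$ on $T$. Put $P=\Phi'(0)$. Every $\varphi\in B$ equals $P\mu$ for some $\mu$ with $\Vert\mu\Vert_\infty=\Vert\varphi\Vert/2$, and also $\varphi=\Phi(\mu)$ if $\Vert\varphi\Vert<2$.
\item[(T2)] The distance $d$ is geodesic, and $d$ and $|\cdot|_x$ are the Kobayashi distance and metric of $T$. In particular, $\Vert x-y\Vert\le6d(x,y)$ and $\Vert v\Vert\le6|v|_x$.
\item[(T3)] The right translations are biholomorphic isometries acting transitively on $T$. A M\"obius automorphism $\gamma$ of $\D$ acts isometrically on $B$ and on $T$ by $\gamma^*\varphi=(\varphi\circ\gamma)(\gamma')^2$. We have $\Phi(\gamma^*\mu)=\gamma^*\Phi(\mu)$, where $\gamma^*\mu=(\mu\circ\gamma)\overline{\gamma'}/\gamma'$.
\item[(T4)] For every $R$ there is $\varrho>0$ such that $T$ contains the norm ball of radius $\varrho$ about each $x\in D_R$. Hence $\tanh d(x,y)\le\Vert x-y\Vert/\varrho$ for $y$ in that ball.
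\end{itemize}
Right translations by elements of $T_b$ and $T_v$ also act biholomorphically and transitively on these spaces \cite[Remark 5.1]{SW}.

Let $x=\Phi(\mu)$ and $f=f^\mu$. Every $v\in B$ can be written as
\begin{equation}\label{tangent}
v(z)=-\frac6\pi f'(z)^2\iint_{f(\D)}\frac{\hat\nu(w)}{(w-f(z))^4}\,dA(w),
\end{equation}
and $|v|_x$ is the least possible $\Vert\hat\nu\Vert_\infty$. For $\mu=0$, this is the formula for $P\hat\nu$. The functional $\lambda(\varphi)=-\frac16\lim_{z\to\infty}z^4\varphi(z)$ satisfies
\begin{equation}\label{lambda}
\lambda(P\nu)=\frac1\pi\iint_\D\nu\,dA,\qquad
\Vert\varphi\Vert=6\sup_\gamma|\lambda(\gamma^*\varphi)|,\qquad \lambda(T)\subset\D .
\end{equation}

We shall take limits along free ultrafilters, which we write as $\lim^*$. A bounded family in $B$ has such a limit in the sense of locally uniform convergence on $\D^*$. If holomorphic maps $g_k:T\to B$ are locally bounded uniformly in large $k$, then $\lim^*g_k$ is holomorphic and its derivative is $\lim^*g_k'$. Indeed, Montel's theorem applies to each point evaluation on each complex line, and a locally bounded map into $B$ with holomorphic point evaluations is holomorphic.

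\begin{lemma}\label{closed}
If $x_k\in D_R$ and $|v_k|_{x_k}\le m$, then $x=\lim^*x_k$ lies in $D_R$, and $v=\lim^*v_k$ satisfies $|v|_x\le m$.
\end{lemma}

\begin{proof}
Write $x_k=\Phi(\mu_k)$ with $\Vert\mu_k\Vert_\infty\le\tanh R$. By compactness, the maps $f^{\mu_k}$ converge to some $f^\mu$ with $\Vert\mu\Vert_\infty\le\tanh R$, and $x=\Phi(\mu)$. Represent $v_k$ by $\hat\nu_k$ with $\Vert\hat\nu_k\Vert_\infty\le m$, extended by zero. The weak-$*$ limit of $\hat\nu_k$ vanishes on $f^\mu(\D^*)$, so we can pass to the limit in \eqref{tangent}.
\end{proof}

For $0<r<1$, the dilation $\sigma_r\varphi(z)=r^{-2}\varphi(z/r)$ is a compact operator on $B$. If $\mu_r(z)=\mu(z/r)$ is extended by zero, then
$$
\sigma_r\Phi(\mu)=\Phi(\mu_r),\qquad\sigma_rP\mu=P\mu_r .
$$
Hence $\sigma_r(D_R)\subset D_R$. The set $T_{\an}=\bigcup_r\sigma_r(T)$ consists of the classes of compactly supported Beltrami coefficients.

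Let $Y$ be a Banach space continuously embedded in $B$. We call an open set $Z\subset Y$ {\it admissible} if the following conditions hold:
\begin{itemize}
\item $T_{\an}\subset Z\subset T$;
\item every $\sigma_r$ is a bounded operator from $B$ to $Y$;
\item $\sup_\gamma\Vert\gamma^*P\nu\Vert_Y<\infty$ for every compactly supported $\nu\in L^\infty(\D)$.
\end{itemize}
Since $\sigma_r=\sigma_{\sqrt r}\,\sigma_{\sqrt r}$, the operator $\sigma_r:B\to Y$ is then compact, and it depends continuously on $r<1$.

The spaces $T$ and $T_0$ are admissible. So is the Weil--Petersson Teichm\"uller space, which is $T\cap Y$ for the M\"obius invariant norm $(\iint|\varphi|^2(|z|^2-1)^2dA)^{1/2}$ (see \cite{TT}). For $T_b$, $T_c$ and $T_v$, admissibility follows from the boundedness of $P:\mathcal L\to\mathcal B$ and $P:\mathcal L_0\to\mathcal B_0$, together with the one-term case of the next lemma.

\begin{lemma}\label{carleson}
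Let $|\nu_k|\le1$ be supported in disjoint hyperbolic disks of radius $R$ whose centers satisfy $1-|p_{k+1}|\le(1-|p_k|)/2$. Then $(c_k)\mapsto\sum c_k\nu_k$ maps $\ell^\infty$ to $\mathcal L$ with norm bounded in terms of $R$.
\end{lemma}

\begin{proof}
The $k$-th disk has mass at most $C(R)(1-|p_k|)$ for $(1-|z|^2)^{-1}dxdy$. It meets a Carleson sector of size $h$ only if $1-|p_k|\le C(R)h$. Summing a geometric series gives the claim.
\end{proof}

\begin{lemma}\label{extension}
Let $Z$ be admissible, and let $g:Z\to B$ be holomorphic and bounded on each $Z\cap D_R$. Then $\tilde g(x)=\lim^*_{r\to1}g(\sigma_rx)$ is holomorphic on $T$ and agrees with $g$ on $T_{\an}$. If $g(Z)\subset T$, then $\tilde g(T)\subset T$. If $g$ satisfies \eqref{growth} on $Z$, then $\tilde g$ satisfies it on $T$.
\end{lemma}

\begin{proof}
The maps $g\circ\sigma_r$ are holomorphic on $T$ and uniformly bounded on each $D_R$. For $x\in T_{\an}$, we have $\sigma_rx\to x$ in $Y$. This proves the first assertion. If $g(Z)\subset T$, then $d(g(\sigma_rx),g(0))\le d(x,0)$ by (T2). The remaining assertions now follow from Lemma \ref{closed} and $K(\sigma_rx)\le K(x)$.
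\end{proof}

\section{Deformations of a strip with a narrow neck}

We identify $\Sigma=\{0<\im z<1\}$ with $\D$ by $\zeta=\tanh\frac\pi2(z-\frac i2)$. A quasiconformal map $w$ of $\Sigma$ onto a plane domain $\Omega$, with complex dilatation $\mu$, determines a point $x=\Phi(\mu)$. A tangent vector $v=\Phi'(\mu)\nu$ pairs with an integrable holomorphic function $\varphi$ on $\Omega$ by
\begin{equation}\label{pairing}
\langle v,\varphi\rangle=\iint_\Sigma\nu\,(\varphi\circ w)(\partial w)^2\,dA,\qquad
|\langle v,\varphi\rangle|\le|v|_x\Vert\varphi\Vert_{L^1(\Omega)} .
\end{equation}
This is the usual duality between tangent vectors and quadratic differentials. The point $x$ and the pairing depend on $w$ only through its boundary values.

In the Banach space of bounded Lipschitz functions $s:\R\to\C$, consider the open set $\mathcal S$ defined by
$$
\sup|\re s|<2,\qquad 0<\inf\im s\le\sup\im s<\tfrac54,\qquad\Vert s'\Vert_\infty<\tfrac14 .
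$$
For $s\in\mathcal S$, the curve $z_s(u)=u+s(u)$ is the graph of a $\frac13$-Lipschitz function $h_s$. Let $\Omega_s$ be the domain between $\R$ and this curve. The map
\begin{equation}\label{ws}
w_s(u+iy)=U+iy\,h_s(U),\qquad U=u+y\re s(u),
\end{equation}
is a bi-Lipschitz homeomorphism of $\Sigma$ onto $\Omega_s$. Its boundary values are $u\mapsto u$ and $u+i\mapsto z_s(u)$. We denote the corresponding point of $T$ by $x_s$. The constant function $s=i$ gives $x_s=0$.

We use the two functions
$$
\varphi_0(w)=\cosh^{-4}\tfrac\pi2(w-\tfrac i2),\qquad
G_\ell(w)=\frac1{\sqrt\pi\,\ell}\,e^{-w^2/\ell^2}\quad(0<\ell<1).
$$
The first is holomorphic for $-\frac12<\im w<\frac32$, and $|\varphi_0(w)|\le Ce^{-|\re w|}$ on every $\Omega_s$. Since $\varphi_0\,dw^2=4\pi^{-2}d\zeta^2$ on $\Sigma$, we have $\langle v,\varphi_0\rangle=\frac4\pi\lambda(v)$ at the origin. Given a holomorphic vector field $V$ on $T$, we set
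$$
F(s)=\langle V(x_s),\varphi_0\rangle,\qquad
F_\ell(s,c)=\langle V(x_s),\varphi_0\,G_\ell(\cdot-c)\rangle\quad(c\in\C).
$$

\begin{lemma}\label{decomposition}
The functions $F$ and $F_\ell$ are holomorphic on $\mathcal S$ and $\mathcal S\times\C$, respectively, and
$$
F(s)=\int_\R F_\ell(s,z_s(a))\,z_s'(a)\,da .
$$
\end{lemma}

\begin{proof}
Fix $s_0\in\mathcal S$. For $s$ near $s_0$, the map
$$
\tilde w_s(u+iy)=w_{s_0}(u+iy)+y\,(s-s_0)(u)
$$
is a small Lipschitz perturbation of a bi-Lipschitz map, and it has the boundary values of $w_s$. Hence it maps $\Sigma$ quasiconformally onto $\Omega_s$ and represents $x_s$. Its dilatation $\mu_s$ is holomorphic in $s$. By (T1), we can write $V(x_s)=\Phi'(\mu_s)\nu_s$ with $\nu_s\in L^\infty(\Sigma)$ holomorphic in $s$ near $s_0$. For both test functions $\varphi$, the function $(\varphi\circ\tilde w_s)(\partial\tilde w_s)^2\in L^1(\Sigma)$ is holomorphic in the parameters. So \eqref{pairing} gives the first assertion.

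By Cauchy's theorem, $\int_\R G_\ell(w-z_s(a))z_s'(a)\,da=1$ for every $w$. After multiplication by $\varphi_0$, this integral converges absolutely in $L^1(\Omega_s)$. Pairing it with $V(x_s)$ proves the formula.
\end{proof}

The next two lemmas express the imbalance described in the introduction. For $a\in\R$, put
$$
b_a(u)=\min\{|u-a|,1\}.
$$

\begin{lemma}\label{neck}
Let $s\in\mathcal S$.
\begin{enumerate}
\item If $\im s$ is a constant $y\le1$, then $K(x_s)\le C/y$.
\item If $\im s=2^{-n}+tb_a$ with $n\ge1$ and $0<t\le1$, then $K(x_s)\le Cn^2/t$.
\end{enumerate}
The constant $C$ is absolute.
\end{lemma}

\begin{proof}
The self-map $(u,y)\mapsto(U,y)$ of $\Sigma$ in \eqref{ws} is bi-Lipschitz with an absolute constant. This proves (1). It also reduces (2) to finding a map $\Sigma\to\Omega_s$ with dilatation at most $Cn^2/t$ and boundary values $U\mapsto U$ and $U+i\mapsto U+ih_s(U)$.

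Put $\ell=2^{-n}$. After a horizontal translation, $h_s\asymp\ell+tb_0$ and $|h_s'|\le Ct$. If $t\le\ell$, then the map $(U,y)\mapsto(U,yh_s(U))$ has dilatation at most $C/\ell\le C/t$.

Suppose that $t>\ell$, and put $\kappa=\ell/t\in[\ell,1)$. A vertical stretch of dilatation $1/t$ takes $\Omega_s$ to the domain $\{0<Y<g(U)\}$, where $g=h_s/t$. We have $g\asymp\kappa+b_0$ and $|g'|\le C$. Define
$$
p(U)=\int_0^U\frac{du}{\kappa+b_0(u)} .
$$
The map $(U,Y)\mapsto(p(U),Y/g(U))$ takes this domain onto $\Sigma$. Its differential is
$$
\frac1g\begin{pmatrix}g/(\kappa+b_0)&0\\-Yg'/g&1\end{pmatrix},
$$
so its dilatation is bounded by an absolute constant. It remains to find a self-map of $\Sigma$ that acts as $p$ on both boundary lines and has dilatation at most $Cn^2$.

The function $p$ is odd, and $p(U)=\log(1+U/\kappa)$ on $[0,1]$. Thus $L=p(1/2)$ satisfies $\log\frac32\le L\le Cn$. Write $p=p_2\circ p_1$, where $p_1=p/(2L)$ on $[-\frac12,\frac12]$ and $p_1$ is the identity elsewhere. Then $p_2'=2L$ on $(-\frac12,\frac12)$, and $\frac12\le p_2'\le2$ elsewhere. So $(u,y)\mapsto(p_2(u),y)$ has dilatation at most $Cn$.

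We extend $p_1$ by $z\mapsto p_1(|z|)z/|z|$ on the half-disk $\Sigma\cap\{|z|<\frac12\}$, by the mirror image of this map on the half-disk about $i$, and by the identity elsewhere. At radius $r=\kappa X<\frac12$, its dilatation is
$$
\frac{p(r)}{rp'(r)}=\Big(1+\frac1X\Big)\log(1+X)\le L+1\le Cn .
$$
The composition of the two extensions is the required map.
\end{proof}

\begin{lemma}\label{smallnorm}
If $s\in\mathcal S$ and $\im s(a)\le2\ell$, then
$$
\Vert\varphi_0\,G_\ell(\cdot-z_s(a))\Vert_{L^1(\Omega_s)}\le C\ell\,e^{-|a|}.
$$
\end{lemma}

\begin{proof}
For $w\in\Omega_s$, put $X=\re(w-z_s(a))$. Since $h_s$ is $\frac13$-Lipschitz, both $\im w$ and $\im z_s(a)$ lie between $0$ and $2\ell+|X|/3$. Therefore
$$
\re\,(w-z_s(a))^2\ge X^2-(2\ell+|X|/3)^2\ge X^2/2-8\ell^2 .
$$
Moreover, $|\varphi_0(w)|\le Ce^{-|a|+|X|}$. The norm is thus at most
$$
\frac C\ell\,e^{-|a|}\int_\R(2\ell+|X|)\,e^{|X|-X^2/(2\ell^2)}\,dX\le C\ell\,e^{-|a|}. \qedhere
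$$
\end{proof}

\section{Growth of holomorphic vector fields (Theorem \ref{main})}

The following lemma will control the shift of contours.

\begin{lemma}\label{gevrey}
Let $A,L\ge1$. Let $I$ be a smooth function on $[0,1]$ such that $|I^{(j)}(t)|/(A^jj!^2)$ is bounded in $j\ge0$ and $t$. Suppose that
$$
|I^{(j)}(t)|\le A^jj!^2\,m(t),\qquad m(t)=\exp\big((L/t)^{1/7}\big),
$$
for all $j\ge0$ and $0<t\le1$. Then $|I(0)|\le3\exp\big((8AL)^{1/6}\big)$.
\end{lemma}

\begin{proof}
Put $S_j(t)=\sum_{k=0}^j(-t)^kI^{(k)}(t)/k!$ and $t_j=1/(8A(j+1))$. Then $S_j(0)=I(0)$ and $S_j'(t)=(-t)^jI^{(j+1)}(t)/j!$. From $(j+1)!\le(j+1)^{j+1}$, we obtain
\begin{align*}
|S_j(t_{j+1})-S_j(t_j)|&\le(j+1)\,8^{-j-1}m(t_{j+1}),\\
|S_{j+1}(t_{j+1})-S_j(t_{j+1})|&\le8^{-j-1}m(t_{j+1}).
\end{align*}
The sum of the right sides is at most $e^{-j-1}m(t_{j+1})$. The same computation on $[0,t_j]$, using the boundedness assumption, shows that $S_j(t_j)\to I(0)$. Since $|S_0(t_0)|\le m(t_0)$, it follows that
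$$
|I(0)|\le\sum_{j\ge0}e^{-j}\exp\big((8AL(j+1))^{1/7}\big).
$$
Young's inequality gives $(8AL(j+1))^{1/7}\le(j+1)/7+(8AL)^{1/6}$, which completes the proof.
\end{proof}

\begin{theorem}\label{liouville}
A holomorphic vector field $V$ on $T$, $T_b$ or $T_v$ that satisfies \eqref{growth} vanishes identically.
\end{theorem}

\begin{proof}
Condition \eqref{growth} is preserved by the automorphisms in (T3), up to a change of $C$. By homogeneity, it is enough to prove that $V(0)=0$, and by Lemma \ref{extension}, we may assume that $V$ is defined on $T$. In view of \eqref{lambda}, it is then enough to prove that $\lambda(V(0))=0$, that is, $F(i)=0$.

Below, $n$ is a large integer and $\ell=2^{-n}$. Constants may depend on $V$ but not on $n$.

\smallskip
\noindent{\it Step 1: a real family containing all the necks.}
Let $J=[-2^n,2^n)$. Let $\mathcal E$ be the finite set consisting of the following functions:
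\begin{itemize}
\item the constant $1$;
\item $b_c-1$, for the integers $c\in J$;
\item $b_c-b_{c-2^{-k}}$, for $1\le k\le n$ and the odd multiples $c\in J$ of $2^{-k}$.
\end{itemize}
A function of the third kind is bounded by $2^{-k}$ and vanishes outside $[c-2,c+1]$. Its derivative is bounded by $2$ and vanishes outside $[c-2^{-k},c]$ and the translates of this interval by $\pm1$. Summing over each level $k$ separately, we obtain
\begin{equation}\label{dictionary}
\sum_{\theta\in\mathcal E}(|\theta|+|\theta'|)\le Cn\quad\text{almost everywhere.}
\end{equation}
For $a\in J$, put $a_k=2^{-k}\lfloor2^ka\rfloor$. The identity
$$
b_{a_n}=1+(b_{a_0}-1)+\sum_{k=1}^n(b_{a_k}-b_{a_{k-1}})
$$
expresses $b_{a_n}$ as the sum of the elements of a subset $\mathcal E(a)\subset\mathcal E$ with at most $n+2$ elements.

For $\xi\in\C^{\mathcal E}$, put $s_\xi=n^{-2}\sum_\theta\xi_\theta\theta$. If $\xi\in[-1,1]^{\mathcal E}$, then $s_\xi$ is real, and $\Vert s_\xi\Vert_\infty+\Vert s_\xi'\Vert_\infty\le C/n$ by \eqref{dictionary}. Let $\chi$ be the probability density on $[-1,1]$ proportional to $\exp(-1/(1-u^2))$. It is of Gevrey class $2$, that is, $\Vert\chi^{(j)}\Vert_{L^1}\le C^jj!^2$ for $j\ge0$. We define
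$$
W(\xi)=\prod_{\theta\in\mathcal E}\chi(\xi_\theta),\qquad
Q_n(\tau)=\int_{\R^{\mathcal E}}F(\tau+s_\xi)\,W(\xi)\,d\xi .
$$
The function $Q_n$ is holomorphic in a neighborhood of $\mathcal R=\{|\re\tau|\le1,\ 0<\im\tau\le1\}$. Lemma \ref{neck} (1) and the continuity of $F$ give
\begin{equation}\label{Qn}
|Q_n(\tau)|\le C\exp\big(C(\im\tau)^{-1/7}\big),\qquad
\lim_{n\to\infty}Q_n(\tau)=F(\tau)\qquad(\tau\in\mathcal R).
\end{equation}

\smallskip
\noindent{\it Step 2: $Q_n$ is small at height $\ell$.}
Let $\tau\in\mathcal R$ with $\im\tau=\ell$. For $a\in\R\setminus\ell\mathbb Z$, put
$$
E_a(\xi)=F_\ell\big(\tau+s_\xi,\ a+\tau+s_\xi(a)\big)\,\big(1+s_\xi'(a)\big).
$$
This is holomorphic in $\xi$ wherever $\tau+s_\xi\in\mathcal S$. By Lemma \ref{decomposition},
\begin{equation}\label{split}
Q_n(\tau)=\int_\R\Big(\int E_a(\xi)W(\xi)\,d\xi\Big)\,da .
\end{equation}
The use of Fubini's theorem is justified by the bound
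\begin{equation}\label{trivial}
|E_a(\xi)|\le C\ell\,e^{-|a|}\exp\big(C2^{n/7}\big)\qquad(\xi\in[-1,1]^{\mathcal E}),
\end{equation}
which follows from \eqref{pairing}, Lemma \ref{neck} (1) and Lemma \ref{smallnorm}.

For $a\in J$, we improve this bound by shifting the contour. Let $\omega\in\R^{\mathcal E}$ be the indicator vector of $\mathcal E(a)$. For $\xi\in[-1,1]^{\mathcal E}$ and $0\le t\le1$, the function $s=\tau+s_{\xi+it\omega}$ belongs to $\mathcal S$, and
$$
\im s=\ell+tn^{-2}b_{a_n},\qquad\im s(a)\le2\ell .
$$
If $t>0$, then $K(x_s)\le Cn^4/t$ by Lemma \ref{neck} (2). Hence \eqref{growth}, \eqref{pairing} and Lemma \ref{smallnorm} give
$$
|E_a(\xi+it\omega)|\le C\ell\,e^{-|a|}\exp\big((Cn^4/t)^{1/7}\big).
$$
Put $I(t)=\int E_a(\xi+it\omega)W(\xi)\,d\xi$. The Cauchy--Riemann equations and integration by parts yield
$$
I^{(j)}(t)=(-i)^j\int E_a(\xi+it\omega)\,\partial_\omega^jW(\xi)\,d\xi .
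$$
The derivative $\partial_\omega^jW$ is a sum of at most $(n+2)^j$ mixed partial derivatives of order $j$. Each has $L^1$-norm at most $C^jj!^2$, because $W$ is a product of probability densities. Thus $\Vert\partial_\omega^jW\Vert_{L^1}\le(Cn)^jj!^2$.

We can now apply Lemma \ref{gevrey} to $I/(C\ell e^{-|a|})$ with $A=Cn$ and $L=Cn^4$. Its boundedness assumption holds because $E_a$ is continuous on the compact set swept out by the contours. We obtain
$$
\Big|\int E_a(\xi)W(\xi)\,d\xi\Big|=|I(0)|\le C\ell\,e^{-|a|}\exp\big(Cn^{5/6}\big)\qquad(a\in J).
$$
Inserting this in \eqref{split}, and using \eqref{trivial} for $a\notin J$, we conclude that
$$
|Q_n(\tau)|\le\epsilon_n:=C2^{-n}\exp\big(Cn^{5/6}\big)+C\exp\big(C2^{n/7}-2^n\big).
$$
Here $\epsilon_n\to0$, and $\epsilon_n$ does not depend on $\re\tau$.

\smallskip
\noindent{\it Step 3: conclusion.}
Fix an interior point $\tau_0$ of $\mathcal R$, and consider harmonic measure at $\tau_0$ in the rectangle $\mathcal R\cap\{\im\tau\ge\ell\}$. Uniformly in large $n$, the bottom side has measure at least some $c>0$. Comparison with half-planes shows that the density with respect to arc length is uniformly bounded. Since $\log|Q_n|$ is subharmonic, Step 2 and \eqref{Qn} give
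$$
\log|Q_n(\tau_0)|\le c\log\epsilon_n+C+C\int_0^1y^{-1/7}\,dy\longrightarrow-\infty .
$$
Therefore $F(\tau_0)=0$. Letting $\tau_0\to i$ gives $F(i)=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{realization}]
Let $V$ be the pull-back by $\psi$ of a constant unit vector field. By (T2), $|V(x)|_x\le1/\dist(\psi(x),\partial\Omega)$. If the infimum were positive, $V$ would satisfy \eqref{growth}, contrary to Theorem \ref{liouville}.
\end{proof}

The upper bound in Theorem \ref{main} (ii) is obtained by tracking the constants in classical arguments of Ahlfors and Bers.

\begin{proposition}\label{constant}
There are absolute constants $C$ and $\alpha$ such that $|v|_x\le\exp(CK(x)^\alpha)\Vert v\Vert$ for all $x\in T$ and $v\in B$.
\end{proposition}

\begin{proof}
We use the upper half-plane $\mathbb U$ in place of $\D$. Represent $x$ by a composition of at most $1+\log_2K(x)$ self-maps of $\mathbb U$ that are $2$-quasiconformal and fix $\infty$. Replace each factor by the Beurling--Ahlfors extension of its boundary values. The new composition still represents $x$. It is $K_1$-quasiconformal and hyperbolically $K_1$-bi-Lipschitz, with $K_1\le CK(x)^\alpha$.

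Let $f$ be a quasiconformal homeomorphism of $\C$ that has the dilatation of this composition on $\mathbb U$ and is conformal on the lower half-plane. Put $\Omega=f(\mathbb U)$ and $\delta=\dist(\cdot,\partial\Omega)$, and define the reflection $h$ by $h(f(\zeta))=f(\bar\zeta)$. By the distortion theorem for $K_1$-quasiconformal maps, the three quantities $\delta(w)$, $\delta(h(w))$ and $|w-h(w)|$ are comparable within a factor $e^{CK_1}$. Koebe's theorem then gives $|dh|\le e^{CK_1}$.

Write $v=(\psi\circ f)(f')^2$, so that $|\psi|\le C\Vert v\Vert\delta^{-2}$ on $h(\Omega)$. Bers' reproducing formula \cite{Be} for a Lipschitz reflection states that
$$
\psi(z)=-\frac3\pi\iint_\Omega\frac{(w-h(w))^2\,h_{\bar w}(w)\,\psi(h(w))}{(w-z)^4}\,dA(w)\qquad(z\in h(\Omega)).
$$
This is a representation \eqref{tangent} with $\Vert\hat\nu\Vert_\infty\le e^{CK_1}\Vert v\Vert$.
\end{proof}

\section{Holomorphic maps close to the identity}

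For a holomorphic map $f:T\to T$, put
$$
\delta(f,R)=\sup_{x\in D_R}d(f(x),x).
$$
We first show that a small displacement grows at most exponentially in $R$.

\begin{lemma}\label{doubling}
For holomorphic self-maps of $T$, the following hold.
\begin{enumerate}
\item If $f_k\to\id$ uniformly in norm on some $D_r$ with $r>0$, then $\delta(f_k,R)\to0$ for every $R$.
\item There are absolute constants $\eta>0$ and $C_0>1$ such that $\delta(f,j+1)\le C_0\,\delta(f,j)$ whenever $j\ge1$ is an integer and $\delta(f,j)\le\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Every point of $D_R$ is $\Phi(\zeta\mu)$ with $\Vert\mu\Vert_\infty=1$ and $|\zeta|\le\tanh R$. The function $\zeta\mapsto(f_k-\id)(\Phi(\zeta\mu))$ is bounded by $12$ on $\D$, and it is uniformly small for $|\zeta|\le\tanh r$. The three circles theorem and (T4) give the claim.

(2) Each point of $D_{j+1}$ lies within distance $2$ of a point of $D_{j-1}$. After conjugating by a right translation, it therefore suffices to treat $j=1$.

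By (T4), choose $\varrho>0$ such that the norm ball of radius $2\varrho$ about each point of $D_2$ lies in $D_3$. By (1), there is $\eta>0$ such that $\delta(g,1)\le\eta$ implies $\Vert g-\id\Vert\le\varrho/2$ on $D_3$. For such $g$, Cauchy's estimate gives $\Vert g'-\id\Vert\le1/2$ within norm distance $\varrho$ of $D_2$.

Let $\delta=\delta(f,1)\le\eta$. If $\delta=0$, then $f=\id$. Otherwise put $N=\lfloor\eta/\delta\rfloor$. As $f$ does not increase $d$, its iterates satisfy $\delta(f^k,1)\le k\delta\le\eta$ for $k\le N$. For $x\in D_2$ and $v=f(x)-x$, we have $\Vert v\Vert\le\varrho/2$, and hence
$$
\Vert f^k(f(x))-f^k(x)-v\Vert\le\Vert v\Vert/2\qquad(0\le k<N).
$$
Summing over $k$ gives $N\Vert v\Vert/2\le\Vert f^N(x)-x\Vert\le\varrho/2$. Thus $\Vert v\Vert\le2\varrho\delta/\eta$, and (T4) completes the proof.
\end{proof}

\begin{theorem}\label{cartan}
Let $f_k:T\to T$ be holomorphic maps such that $f_k(0)\to0$ and $f_k'(0)\to\id$ in operator norm. Then $f_k=\id$ for all large $k$.
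\end{theorem}

\begin{proof}
We first prove that $\delta_k=\delta(f_k,1)\to0$. By (T1), the homogeneous Taylor term $P_{k,m}$ of degree $m$ at $0$ has norm at most $6\cdot2^{-m}$. Suppose that $m\ge2$ is the least degree for which $P_{k,m}\not\to0$. Then the $m$-jet of $f_k$ at $0$ is $\id+P_{k,m}+o(1)$. By Cauchy's estimates, the derivatives of $f_k$ of order at most $m$ change by $o(1)$ when $0$ is replaced by a point tending to $0$. Hence, for fixed $N$, the $m$-jet of $f_k^N$ is $\id+NP_{k,m}+o(1)$. This gives $N\limsup_k\Vert P_{k,m}\Vert\le6\cdot2^{-m}$ for every $N$, a contradiction. So $f_k\to\id$ uniformly on $\{\Vert x\Vert\le1\}$, and $\delta_k\to0$ by Lemma \ref{doubling} (1).

Suppose now that $\delta_k>0$ along a subsequence, to which we pass. Choose $x_k\in D_1$ with $d(f_k(x_k),x_k)\ge\delta_k/2$. We conjugate $f_k$ by a right translation that takes $x_k$ to $0$, and then by a suitable $\gamma^*$. By (T1) and \eqref{lambda}, we obtain maps $g_k$ with
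$$
|\lambda(g_k(0))|\ge c\,\delta_k
$$
for an absolute constant $c>0$. Lemma \ref{doubling} (2) shows that, for each integer $j\geq 1$ and all large $k$,
$$
\delta(g_k,j)\le\delta(f_k,j+1)\le C_0^j\delta_k .
$$
Consequently, $V=\lim^*(g_k-\id)/\delta_k$ is a holomorphic vector field on $T$ with $\lambda(V(0))\ne0$.

To estimate $V$, fix $x\in T$ and a right translation $\Theta$ with $\Theta(x)=0$. By (T1) and (T2), as $y\to x$,
$$
|y-x|_x\le\tfrac12\Vert\Theta'(x)(y-x)\Vert=\tfrac12\Vert\Theta(y)\Vert+O(\Vert y-x\Vert^2)\le(3+o(1))\,d(x,y).
$$
Taking $y=g_k(x)$ and using Lemma \ref{closed}, we find that $|V(x)|_x\le4C_0^{\,d(0,x)+1}$. This contradicts Theorem \ref{liouville}.
\end{proof}

For the applications, we need a weaker hypothesis that involves only compactly supported Beltrami differentials. Let $Z$ be admissible and $f:Z\to T$ holomorphic. For compactly supported $\nu\in L^\infty(\D)$, put
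$$
\Delta_\nu(f)=\sup_\gamma\Vert(f'(0)-\id)\gamma^*P\nu\Vert .
$$

\begin{theorem}\label{local}
Let $Z$ be admissible, and let $f_k:Z\to T$ be holomorphic. Suppose that $\Vert f_k(0)\Vert\to0$ and $\Delta_\nu(f_k)\to0$ for every compactly supported $\nu$. Then $f_k=\id$ on $T_{\an}$ for all large $k$.
\end{theorem}

\begin{proof}
Small multiples of $\gamma^*P\nu$ lie in $T_{\an}$. By Lemma \ref{extension}, we may therefore assume that $Z=T$. By Theorem \ref{cartan}, it is enough to prove that $f_k'(0)\to\id$ in operator norm.

Let $\gamma_k$ be any sequence of M\"obius automorphisms, and put $g_k=\gamma_k^*\circ f_k\circ(\gamma_k^*)^{-1}$. Define
$$
\Lambda_k(\mu)=\lambda(g_k'(0)P\mu),\qquad\Lambda(\mu)=\lambda(P\mu)=\frac1\pi\iint_\D\mu\,dA .
$$
By (T1) and \eqref{lambda}, it suffices to show that $\Lambda_k\to\Lambda$ uniformly for $\Vert\mu\Vert_\infty\le1$.

The Schwarz lemma for $\zeta\mapsto\lambda(g_k(\Phi(\zeta\mu)))$ gives $\Vert\Lambda_k\Vert\le1$. Let $1_r$ be the indicator function of $\{|z|<r\}$. The vectors $P(\mu1_r)$ with $\Vert\mu\Vert_\infty\le1$ form a relatively compact subset of $B$. The operators $g_k'(0)$ have norm at most $3$ and, by hypothesis, converge to the identity at each point of this subset. Hence $\Lambda_k(\mu1_r)\to\Lambda(\mu1_r)$ uniformly in $\mu$. In particular, $\Lambda_k(1_r)\to r^2$.

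Since $1_r$ and $\mu(1-1_r)$ have disjoint supports,
$$
|\Lambda_k(1_r)|+|\Lambda_k(\mu(1-1_r))|\le1 .
$$
We also have $|\Lambda(\mu(1-1_r))|\le1-r^2$. It follows that $\limsup_k\Vert\Lambda_k-\Lambda\Vert\le2(1-r^2)$, and we let $r\to1$.
\end{proof}

\section{Contractions and starlike domains (Theorem \ref{applications})}

Phillips' lemma (see \cite[Chapter VII]{Di}) states that if $\Lambda_k\in(\ell^\infty)^*$ tend to $0$ pointwise, then $\sum_j|\Lambda_k(e_j)|\to0$, where $e_j$ are the coordinate vectors. Composing with norming functionals gives the following form.
\begin{itemize}
\item[(P)] If bounded operators $S_k:\ell^\infty\to B$ tend to $0$ pointwise, then $\Vert S_ke_k\Vert\to0$.
\end{itemize}
The difference between BMO and VMO enters here: the sums in Lemma \ref{carleson} belong to $\mathcal L$, but in general not to $\mathcal L_0$.

\begin{theorem}\label{nocontraction}
Let $Z$ be one of $T_b$, $T_c$ and $T$. Let $H_t:Z\to T$ $(0\le t\le1)$ be holomorphic maps such that $t\mapsto H_t(x)\in B$ is continuous for each $x\in Z$. If $H_0=\id$, then $H_t=\id$ on $T_{\an}$ for every $t$. In particular, $Z$ is not holomorphically contractible.
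\end{theorem}

\begin{proof}
Let $Y$ be $\mathcal B$ or $B$, according to the case. The set of $t$ such that $H_t=\id$ on $T_{\an}$ is closed and contains $0$. We prove that it is open. Let $t_0$ belong to it and let $t_k\to t_0$. By Cauchy's formula and dominated convergence, the operators
$$
A_k=H_{t_k}'(0)-H_{t_0}'(0):Y\to B
$$
tend to $0$ pointwise. By Theorem \ref{local}, it suffices to show that $\Vert A_k\gamma_k^*P\nu\Vert\to0$ for every compactly supported $\nu$ with $|\nu|\le1$ and every sequence $\gamma_k$.

Suppose that these norms are bounded away from $0$ along a subsequence. The functions $\nu_k=\gamma_k^*\nu$ are supported in hyperbolic disks of a fixed radius, with centers $p_k$. Passing to a further subsequence, we have one of two cases.

If the $p_k$ stay in a compact subset of $\D$, then the vectors $P\nu_k$ lie in a compact subset of $Y$. By the Banach--Steinhaus theorem, $A_k\to0$ uniformly on this subset, which is a contradiction.

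If $|p_k|\to1$, we may assume that the $\nu_k$ satisfy the conditions of Lemma \ref{carleson}. Then $S_k(c)=A_kP(\sum_jc_j\nu_j)$ defines bounded operators $\ell^\infty\to B$ that tend to $0$ pointwise. By (P), $\Vert A_kP\nu_k\Vert\to0$, which is again a contradiction.
\end{proof}

The next theorem covers, in particular, every torsion-free Fuchsian group of the second kind.

\begin{theorem}\label{surfaces}
If a hyperbolic Riemann surface $X=\D/G$ has unbounded injectivity radius, then its Teichm\"uller space $T(G)$ is not holomorphically contractible.
\end{theorem}

\begin{proof}
We regard $T(G)\subset T$ as the image under $\Phi$ of the $G$-invariant Beltrami coefficients. Choose $r_j\to1$ and M\"obius automorphisms $\gamma_j$ such that the disks $U_j=\gamma_j(\{|z|<r_j\})$ project injectively onto disjoint subsets of $X$. For $\mu\in L^\infty(\D)$, let $E_j\mu$ be the $G$-invariant Beltrami differential that vanishes outside $G(U_j)$ and satisfies $\gamma_j^*E_j\mu=\mu_{r_j}$ on $\{|z|<r_j\}$.

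Suppose that $\Phi(\mu)=\Phi(\mu')$. Then $f^\mu=f^{\mu'}\circ h$ on $\D$, where $h$ is quasiconformal and fixes $\mathbb S$ pointwise. Transplanting $h$ to all translates of $U_j$ and extending it by the identity shows that $\Phi(E_j\mu)=\Phi(E_j\mu')$. Hence $E_j$ induces a map $\iota_j:T\to T(G)$, which is holomorphic by (T1). Since $\gamma_j^*E_j\mu\to\mu$ in measure, $\gamma_j^*\iota_j(x)\to x$ pointwise on $\D^*$.

Suppose that $H$ is a holomorphic contraction of $T(G)$. By (T2) and Lemma \ref{closed},
$$
\widetilde H_t(x)={\lim_j}^*\,\gamma_j^*H_t(\iota_j(x))
$$
defines holomorphic self-maps of $T$. The map $\widetilde H_0$ is the identity, $\widetilde H_1$ is constant, and $\widetilde H_t(0)$ is continuous in $t$.

We claim that $\widetilde H_t'(0)$ is continuous in operator norm. Otherwise there are $t_k\to t_0$, functions $|\mu_k|\le1$ and increasing indices $j_k$ for which the norms
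$$
\Vert(H_{t_k}'(0)-H_{t_0}'(0))PE_{j_k}\mu_k\Vert
$$
are bounded away from $0$. The functions $E_{j_k}\mu_k$ are $G$-invariant and have disjoint supports, so this contradicts (P) as in the preceding proof.

By Theorem \ref{cartan}, $\widetilde H_t=\id$ exactly when $\widetilde H_t(0)=0$ and $\widetilde H_t'(0)=\id$, and the set of such $t$ is both open and closed. It contains $0$ but not $1$, which is impossible.
\end{proof}

Finally, we treat starlike domains. The result applies also to the spaces that do have a holomorphic contraction.

\begin{theorem}\label{nostar}
Let $Z\subset Y$ be admissible, and let $\Omega$ be a starlike domain in a complex Banach space. There are no holomorphic maps $\iota:Z\to\Omega$ and $p:\Omega\to Z$ with $p\circ\iota=\id$.
\end{theorem}

\begin{proof}
Suppose that such maps exist. We may assume that $\Omega$ is starlike about the origin. Put $H_t(x)=p(t\iota(x))$ for $0\le t\le1$. Then $H_t(0)$ is continuous in $t$, and
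$$
H_t'(0)=t\,p'(t\iota(0))\,\iota'(0)
$$
is continuous in $t$ for the operator norm on $Y$. If $H_{t_0}=\id$ on $T_{\an}$ and $t_k\to t_0$, then
$$
\Delta_\nu(H_{t_k})\le C\,\Vert H_{t_k}'(0)-H_{t_0}'(0)\Vert_{Y\to Y}\,\sup_\gamma\Vert\gamma^*P\nu\Vert_Y\longrightarrow0 .
$$
By Theorem \ref{local}, the closed set of those $t$ for which $H_t=\id$ on $T_{\an}$ is also open. It contains $1$, and therefore it contains $0$. But $H_0$ is constant. This contradiction completes the proof of Theorem \ref{applications}.
\end{proof}

\end{document}
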